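\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\w}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\ECH}{\mathrm{ECH}}
\newcommand{\can}{\mathrm{can}}

\begin{document}
\title{Infinite Elementary Capacities and Anosov Energy Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the alternative ECH capacities of a cotangent disk bundle over a closed oriented surface of genus at least two are infinite. This strengthens Beiner's theorem for the ECH capacities and answers one of his questions. The same method shows that a closed K\"ahler surface with $b_2^+>1$ has infinite alternative capacities. We also prove that for $n\geq 3$ no closed hypersurface in $\R^{2n}$, or in a closed uniruled symplectic $2n$-manifold, has an Anosov characteristic flow. No orientability or contact-type hypothesis is needed. Together with Beiner's results for $n=2$, this settles in every dimension a question asked by Herman in 1998.
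\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Hutchings has attached two sequences of capacities to a symplectic 4-manifold $(X,\w)$. The \emph{ECH capacities} $c_k^{\ECH}$ \cite{HutQ} are built from embedded contact homology. The \emph{alternative}, or \emph{elementary}, capacities $c_k^{\Alt}$ \cite{HutAlt} record the energy at which every almost-complex structure must have a holomorphic curve through $k$ given points. For Liouville domains,
\begin{equation}\label{eq:compare}
c_k^{\Alt}(X,\w)\leq c_k^{\ECH}(X,\w).
\end{equation}

Beiner \cite[Thms.~1.2, 1.4]{Bei} proved that the ECH capacities are infinite for connected Liouville domains with disconnected boundary, and deduced the same for cotangent disk bundles of oriented surfaces of genus at least two. He then used his argument to exclude oriented Anosov energy surfaces in $\R^4$. His theorems constrain algebraic counts of holomorphic curves, and leave open whether the curves themselves can be made to disappear. In this paper we make them disappear in two settings. The first sharpens the theorem on cotangent bundles, and the second treats Anosov energy surfaces in all higher dimensions.

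\subsection{Statement of main results}

\subsubsection{Cotangent bundles}
Our first theorem answers a question from \cite[\S4.5]{Bei}.

\begin{theorem}\label{thm:cot}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. For every cotangent disk bundle $D^*\Sigma_g$ and every $k\geq1$,
\[c_k^{\Alt}(D^*\Sigma_g,\w_\can)=\infty.\]
\end{theorem}

By \eqref{eq:compare}, this implies \cite[Thm.~1.4]{Bei}. Every other closed connected surface has a cotangent disk bundle with finite ECH capacities \cite{HutQ,FR,Bei}, so the hypothesis on the surface is sharp.

Whether the alternative capacities can be infinite at all was asked in \cite[Rem.~3.11]{Hut26}. The examples found since, again by Beiner \cite{Bei2}, are closed manifolds containing a 3-torus on which the periods of $\w$ are rationally independent. To our knowledge Theorem~\ref{thm:cot} gives the first Liouville domains with infinite alternative capacities, and the corollaries below give the first examples with a rational symplectic form.

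\begin{corollary}\label{cor:Lag}
A symplectic 4-manifold containing a closed embedded orientable Lagrangian surface of genus at least two has infinite alternative capacities.
\end{corollary}

In particular, all the examples of \cite[\S4.3]{Bei} have infinite alternative capacities.

\subsubsection{Closed anti-invariant forms}
Theorem~\ref{thm:cot} comes from a general criterion. A 2-form $\beta$ is \emph{$J$-anti-invariant} if $\beta(J\cdot,J\cdot)=-\beta$. The completion $\widehat X$ and the space $\mathcal J(X)$ are recalled in \S\ref{ssec:alt}.

\begin{theorem}\label{thm:crit}
Let $(X,\w)$ be a closed symplectic 4-manifold or a non-degenerate four-dimensional Liouville domain. Suppose that for some $J_0\in\mathcal J(X)$ there is a closed $J_0$-anti-invariant 2-form $\beta$ on $\widehat X$ which does not vanish identically on $X$. If $\pd X\neq\varnothing$, suppose also that $\beta=d\nu$ on the cylindrical end, where $|\nu|\to0$ at infinity in a translation-invariant metric. Then $c_k^{\Alt}(X,\w)=\infty$ for all $k\geq1$.
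\end{theorem}

\begin{corollary}\label{cor:Kahler}
A closed connected K\"ahler surface $(X,\w)$ has finite alternative capacities if and only if $b_2^+(X)=1$.
\end{corollary}

The ``if'' direction is due to Beiner \cite{Bei2}. The idea of removing curves by deforming $J$ along a holomorphic 2-form comes from Lee--Parker \cite{LP}, and \cite{Bei2} shows that a variant of the capacities, defined with \emph{tame} almost-complex structures, is infinite for many closed manifolds. The Lee--Parker deformation is tamed by $\w$ but is not compatible with it, so it does not bound $c_k^{\Alt}$. We use the point constraint to find a compatible deformation with the same effect.

\subsubsection{Hamiltonian Anosov flows}
The \emph{characteristic flow} of a co-oriented hypersurface $Y$ in a symplectic manifold $(W,\Omega)$ is the flow of a non-vanishing vector field spanning $\ker(\Omega|_Y)$.

\begin{question}[Herman \cite{Her}]\label{q:Her}
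Is there a smooth closed hypersurface in $\R^{2n}$ whose characteristic flow is Anosov?
\end{question}

For $n=2$, Beiner constructs examples and proves that their stable and unstable bundles can never be orientable \cite[Prop.~1.10, Thm.~1.12]{Bei}. For $n\geq3$ he excludes geodesic flows and suspensions, and expects a negative answer in general \cite[\S4.4]{Bei}. We confirm this by showing that an Anosov hypersurface makes a genus-zero, tame analogue of $c_1^{\Alt}$ infinite.

\begin{theorem}\label{thm:Ano}
Let $(W,\Omega)$ be a closed symplectic manifold of dimension $2n\geq6$ containing a closed hypersurface with Anosov characteristic flow. Then for every $L>0$ there are an $\Omega$-tame almost-complex structure and a point of $W$ through which no non-constant holomorphic sphere of area at most $L$ passes.
\end{theorem}

\begin{corollary}\label{cor:Her}
For $n\geq3$, no closed hypersurface in $\R^{2n}$, or in a closed symplectically uniruled $2n$-manifold, has an Anosov characteristic flow.
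\end{corollary}

For Reeb flows, Macarini--Paternain \cite{MP} obtained obstructions from the invariant Lagrangian bundle of an Anosov flow. Our last step combines their index computation with the dimension count of Viterbo and Eliashberg for negatively curved Lagrangians \cite[Thm.~1.7.5]{EGH}.

The main difficulty is that an Anosov hypersurface need not be of contact type, or even stable \cite{CFP}. Stretching the neck along such a hypersurface gives no a priori bound on Hofer energy, and the limit may be one of the \emph{feral curves} of Fish--Hofer \cite{FH2}. We show that hyperbolicity restores the bound (Proposition~\ref{prop:flux}). The neck-stretching framework and the exponential estimate \eqref{eq:Gron} follow \cite{FH2}, and curves of small energy in this setting are also studied in \cite{CGP}. The use of shadowing on the slices of a cylinder of small energy appears, for Floer cylinders, in \cite[\S6]{CGG}.

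\subsection*{Outline}
Section~\ref{sec:back} collects definitions and quoted results. Section~\ref{sec:proofs} contains the proofs; those in \S\S\ref{ssec:crit}--\ref{ssec:cot} are independent of those in \S\ref{ssec:Ano}. Section~\ref{sec:further} records what we have not proved.

\section{Background on elementary capacities and Anosov flows}\label{sec:back}

\subsection{The alternative capacities}\label{ssec:alt}
A \emph{Liouville domain} is a compact symplectic manifold $(X,\w=d\lambda)$ such that $\lambda$ restricts to a positive contact form on $\pd X$. It is \emph{non-degenerate} if all its Reeb orbits are. Its completion is $\widehat X=X\cup([0,\infty)_s\times\pd X)$; for $X$ closed we put $\widehat X=X$.

Let $\mathcal J(X)$ be the set of almost-complex structures on $\widehat X$ which are $\w$-compatible on $X$ and cylindrical on the end. The latter means that $J$ is $s$-invariant there, sends $\pd_s$ to the Reeb field, and restricts to a $d\lambda$-compatible structure on the contact planes.

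A \emph{curve} in $\widehat X$ is a $J$-holomorphic map $u$ from a closed, possibly disconnected, Riemann surface with finitely many punctures, which is non-constant on each component and asymptotic to a Reeb orbit at each puncture. Its energy $\mathcal E(u)$ is its symplectic area if $X$ is closed, and the total action of its asymptotic orbits otherwise. Stokes' theorem gives
\begin{equation}\label{eq:area}
\int_{u^{-1}(X)}u^*\w\leq\mathcal E(u).
\end{equation}

\begin{definition}[\cite{HutAlt}]
If $X$ is a closed symplectic 4-manifold or a non-degenerate four-dimensional Liouville domain, then
\[c_k^{\Alt}(X,\w)=\sup_{\substack{J\in\mathcal J(X)\\ x_1,\dots,x_k\in X\text{ distinct}}}\ \inf\{\mathcal E(u): u\text{ is a $J$-holomorphic curve through all the }x_i\}.\]
For other symplectic 4-manifolds one takes the supremum over embedded disjoint unions of such $X$.
\end{definition}

These numbers are non-decreasing in $k$, monotone under symplectic embeddings, and scale linearly with $\w$ \cite{HutAlt}.

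\subsection{Holomorphic curves}
We use the following two results.

\begin{lemma}[Monotonicity, \cite{Sik}]\label{lem:mono}
On an almost Hermitian manifold of bounded geometry there are constants $c>0$ and $0<r_0<1$ with the following property. Let $r\leq r_0$, and let $u$ be a proper holomorphic map from a surface without boundary to the open ball $B_r(p)$, non-constant on each component and passing through $p$. Then $u$ has area at least $cr^2$. The constants can be kept fixed under small perturbations of the almost-complex structure.
\end{lemma}

\begin{theorem}[Fish--Hofer {\cite[Thm.~1]{FH1}}]\label{thm:FH}
Let $N_1\subset N_2\subset\cdots$ be precompact open sets with smooth boundary exhausting an almost Hermitian manifold $N$. Let $u_k$ be proper holomorphic maps to $N_k$ from genus-zero surfaces without boundary, non-constant on each component, whose area in each compact set is bounded independently of $k$. Then a subsequence converges, in the Gromov sense on compact sets, to a proper nodal curve of genus zero in $N$.
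\end{theorem}

If every $u_k$ passes through a point $p$, then by Lemma~\ref{lem:mono} some non-constant component of the limit does too.

\subsection{Anosov flows}
The flow of a non-vanishing vector field $R$ on a closed Riemannian manifold $Y$ is \emph{Anosov} if there is a continuous invariant splitting $TY=\langle R\rangle\oplus E^s\oplus E^u$, with $E^s$ exponentially contracted in forward time and $E^u$ in backward time. We do not assume these bundles are orientable. All closed orbits are hyperbolic, and only finitely many have period below any given bound.

We need the shadowing theorem in its parametrized form \cite[\S18.1]{KH}. It provides $\eta>0$ with the following property. Let $V$ generate a flow on a compact manifold $N$, possibly with boundary, and let $\alpha:N\to Y$ be a smooth map with $|d\alpha(V)-R|\leq\eta$. Then there is a continuous map $\bar\alpha:N\to Y$ taking each orbit of $V$ to an orbit of $R$ and distorting time by a factor of at most two.

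\begin{lemma}\label{lem:shadow}
Let $\gamma_t:\R/\ell_t\Z\to Y$, for $t\in[t_0,t_1]$, be a smooth family of loops with $|\dot\gamma_t-R|\leq\eta$. Then $\ell_{t_0}/4\leq\ell_{t_1}\leq4\ell_{t_0}$.
\end{lemma}

\begin{proof}
Apply the shadowing theorem to the annulus formed by the domains of the $\gamma_t$. The map $\bar\alpha$ wraps the $t$-th circle around a closed orbit in total time $P_t\in[\ell_t/2,2\ell_t]$. The $P_t$ are bounded, so the image of $\bar\alpha$ lies in finitely many closed orbits, and by connectedness in just one. The degree with which a circle covers this orbit does not depend on $t$. Hence $P_t$ is constant.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:crit}}\label{ssec:crit}
We start with linear algebra. For an $\w$-compatible $J$ on a four-dimensional symplectic vector space, let $\Lambda_J^-$ be the plane of anti-invariant 2-forms. These forms vanish on complex lines, and the self-dual forms of the metric $\w(\cdot,J\cdot)$ are $\R\w\oplus\Lambda^-_J$. A conformal structure is equivalent to a 3-plane of 2-forms that is positive definite for the wedge product. Therefore $J\mapsto\Lambda_J^-$ is a diffeomorphism from the compatible complex structures to the positive definite 2-planes in $\{\gamma:\gamma\wedge\w=0\}$.

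Choose a small open ball $B$ in the interior of $X$, centred at a point $p$, with $\beta\neq0$ on $\overline B$. On $\overline B$ the forms $\beta$ and $\beta'=\beta(J_0\cdot,\cdot)$ span $\Lambda^-_{J_0}$. Fix $L>0$. We will find $J\in\mathcal J(X)$ with no curve of energy at most $L$ through $p$. This proves $c_1^{\Alt}\geq L$, and hence the theorem.

Let $\mathcal U$ be a small $C^\infty$-neighbourhood of $J_0$ among the elements of $\mathcal J(X)$ that equal $J_0$ outside $B$. Let $\mathcal M$ be the set of curves through $p$, of energy at most $L$, which are holomorphic for some element of $\mathcal U$.

\smallskip\noindent\emph{Step 1: a gap in the periods of $\beta$.}
If $\pd X\neq\varnothing$, subtract from $\beta$ the differential of $\nu$ times a cutoff function on the end. The result is compactly supported and defines a class $b\in H^2(X,\pd X;\R)$. If $X$ is closed, put $b=[\beta]$. A curve $u$ has a class $[u]\in H_2(X,\pd X;\Z)$. Since $|\nu|\to0$ and the loops around the punctures have bounded length, we have
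\[\int u^*\beta=\langle b,[u]\rangle,\]
where the integral is the limit over truncations of the domain.

Represent a basis of $H^2(X,\pd X;\R)$ by forms supported in the interior of $X$. By \eqref{eq:area}, their integrals over curves in $\mathcal M$ are uniformly bounded. So only finitely many classes $[u]$ occur, and there is $\ep>0$ with
\begin{equation}\label{eq:gap}
\int u^*\beta\notin(0,\ep)\qquad\text{for all }u\in\mathcal M.
\end{equation}

\smallskip\noindent\emph{Step 2: a function of mean zero that is positive on curves.}
Fix $\chi\geq0$ compactly supported in $B$ with $\int\chi\,\w^2=1$. For small $r$, take $0\leq\chi_r\leq1$ equal to one on $B_r(p)$ and supported in $B_{2r}(p)$. Put
\[f=\chi_r-m_r\chi,\qquad m_r=\int\chi_r\,\w^2\leq Cr^4.\]
Then $\int f\w^2=0$. For $u\in\mathcal M$, Lemma~\ref{lem:mono} and \eqref{eq:area} give
\[\int u^*(f\w)\geq c'r^2-Cr^4L\max\chi,\]
with $c'>0$ independent of $r$ and $u$. Fix $r$ so that the right side is positive. Since $f\leq1$,
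\begin{equation}\label{eq:pos}
0<\int u^*(f\w)\leq L\qquad\text{for all }u\in\mathcal M.
\end{equation}

\smallskip\noindent\emph{Step 3: the deformation.}
The form $f\w^2$ is the differential of a 3-form compactly supported in $B$. Wedging with $\w$ is an isomorphism from 1-forms to 3-forms. So there is a 1-form $\alpha$, compactly supported in $B$, with $d\alpha\wedge\w=f\w^2$. Set
\[\gamma_t=\beta+t(d\alpha-f\w),\qquad\text{so that}\quad\gamma_t\wedge\w=0.\]
For small $t$, the forms $\gamma_t$ and $\beta'$ span a positive definite plane orthogonal to $\w$ at each point of $\overline B$. Let $J_t$ be the corresponding $\w$-compatible structure on $B$. It equals $J_0$ near $\pd B$, and we extend it by $J_0$. Then $\gamma_t$ is $J_t$-anti-invariant on all of $\widehat X$, and $J_t\to J_0$ smoothly as $t\to0$.

Choose $0<t<\ep/L$ with $J_t\in\mathcal U$. Suppose $u$ is a $J_t$-holomorphic curve through $p$ of energy at most $L$. Then $u^*\gamma_t=0$ and $\int u^*d\alpha=0$, so \eqref{eq:pos} gives
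\[\int u^*\beta=t\int u^*(f\w)\in(0,\ep).\]
This contradicts \eqref{eq:gap}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Kahler}]
For a K\"ahler surface, $b_2^+=1+2h^{2,0}$. If $b_2^+>1$, apply Theorem~\ref{thm:crit} to the real part of a non-zero holomorphic 2-form. Every closed symplectic 4-manifold with $b_2^+=1$ has finite alternative capacities by \cite{Bei2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cot}}\label{ssec:cot}
Any neighbourhood of the zero-section contains a rescaled copy of any disk bundle. It therefore suffices to treat the unit disk bundle of a metric of curvature $-1$. This Liouville domain is non-degenerate, since the geodesic flow is Anosov. The form we construct on it is related to McDuff's magnetic form \cite{McD} and to the hyperk\"ahler structure near the zero-section \cite{Fei}.

The unit circle bundle $S^*\Sigma_g$ has a coframe consisting of the contact form $\lambda$, its rotation $\mu$ by a right angle, and the connection form $\theta$. They satisfy
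\[d\lambda=\theta\wedge\mu,\qquad d\mu=-\theta\wedge\lambda,\qquad d\theta=\lambda\wedge\mu.\]
Let $R,H,V$ be the frame dual to $\lambda,\mu,\theta$; thus $R$ is the Reeb field. The complement of the zero-section in $T^*\Sigma_g$ is $(0,\infty)_r\times S^*\Sigma_g$, with
\[\w_\can=d(r\lambda)=dr\wedge\lambda+r\,\theta\wedge\mu.\]
Choose a smooth positive function $\rho(r)$ equal to $1$ for $r\leq\frac12$ and to $r$ for $r\geq1$. Put $e_1=\pd_r$ and $e_2=V/r$, and define
\[J_0e_1=R/\rho,\qquad J_0e_2=H/\rho,\qquad h(r)=\exp\Big(-\int_0^r\frac{t\,dt}{\rho(t)^2}\Big),\]
\[\beta=d(h\theta)=h\Big(\lambda\wedge\mu-\frac{r}{\rho^2}\,dr\wedge\theta\Big).\]
We have $\w_\can(e_i,J_0e_j)=\delta_{ij}/\rho$ and $\w_\can(e_1,e_2)=\w_\can(J_0e_1,J_0e_2)=0$, so $J_0$ is compatible. We also have
\[\beta(e_i,J_0e_j)=0,\qquad \beta(e_1,e_2)=-h/\rho^2=-\beta(J_0e_1,J_0e_2),\]
so $\beta$ is anti-invariant.

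For $r\leq\frac12$, the structure $J_0$ sends the vertical lift of a vector to its horizontal lift, and $h=e^{-r^2/2}$. The form $\lambda\wedge\mu$ is the pulled-back area form of $\Sigma_g$, and $r\,dr\wedge\theta$ is the area form of the fibres composed with vertical projection. Hence $J_0$ and $\beta$ extend smoothly over the zero-section.

For $r=e^s\geq1$ we have $J_0\pd_s=R$ and $J_0V=H$, so $J_0$ is cylindrical. There $h$ is a constant multiple of $e^{-s}$, so the primitive $\nu=h\theta$ tends to zero. Theorem~\ref{thm:crit} now applies.\qed

\smallskip
Corollary~\ref{cor:Lag} follows from the Weinstein neighbourhood theorem and monotonicity of the capacities.

\subsection{Proof of Theorem~\ref{thm:Ano}}\label{ssec:Ano}
Let $Y\subset W$ be the hypersurface, which we may take to be connected. Put $\w=\Omega|_Y$, and let $R$ span $\ker\w$ and generate the Anosov flow. We first bound the Hofer energy of holomorphic spheres in long necks. We then show that curves of finite Hofer energy in $\R\times Y$ miss a generic point.

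\subsubsection{Curves in $\R\times Y$}
Choose a 1-form $\lambda_0$ on $Y$ with $\lambda_0(R)=1$. On $\R_a\times Y$, the kernel of $\w$ is the integrable plane field $F=\langle\pd_a,R\rangle$. Fix a translation-invariant $J_0$ with $J_0\pd_a=R$ that restricts to an $\w$-compatible structure on $\ker\lambda_0\subset TY$. Let $\mathcal J_Y$ be the set of almost-complex structures $J$ on $\R\times Y$ such that:
\begin{itemize}
\item $J=J_0$ on $F$, and $J=J_0$ outside $(-1,1)\times Y$;
\item $\w(v,Jv)>0$ for all $v\notin F$.
\end{itemize}

Fix $J\in\mathcal J_Y$; constants may depend on it. The form $\lambda=-da\circ J$ agrees with $\lambda_0$ on $F$ and outside $(-1,1)\times Y$. Define
\[|v|_0^2=(da\wedge\lambda)(v,Jv)=da(v)^2+\lambda(v)^2,\qquad |v|_\w^2=\w(v,Jv).\]
Their sum is a $J$-invariant metric of bounded geometry, for which $a$ is 1-Lipschitz. The two terms are the squared lengths of the components of $v$ in $F$ and in $\xi=\ker da\cap\ker\lambda$. Consequently, if $\sigma$ is a bounded 2-form with $\sigma|_F=0$, then for every $\kappa>0$ there is $C_\kappa$ with
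\begin{equation}\label{eq:CS}
|\sigma(v,Jv)|\leq\kappa|v|_0^2+C_\kappa|v|_\w^2.
\end{equation}
This applies to $\sigma=d\lambda$, since $d\lambda(\pd_a,R)=0$.

Let $u$ be a $J$-holomorphic map, non-constant on each component. We write $a$ for $a\circ u$ and call $E(u)=\int u^*\w$ the \emph{energy}. The area of $u$ is $E(u)+\int u^*(da\wedge\lambda)$. In a conformal coordinate $x+iy$ we have $u^*\lambda=a_x\,dy-a_y\,dx$. Hence $u^*(da\wedge\lambda)=|\nabla a|^2dx\wedge dy$, and \eqref{eq:CS} gives
\begin{equation}\label{eq:Lap}
|\Delta a|\leq\kappa|\nabla a|^2+C_\kappa\,\w(u_x,u_y).
\end{equation}
In particular, $a$ is harmonic when $E(u)=0$.

Say that $u$ is \emph{proper over} an interval $I$ if $a^{-1}(K)$ is compact and disjoint from the boundary of the domain for all compact $K\subset I$. For a regular value $t\in I$, define the \emph{flux}
\[\ell(t)=\int_{a^{-1}(t)}u^*\lambda\geq0,\]
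orienting $a^{-1}(t)$ as the boundary of $\{a\leq t\}$. The coarea formula gives
\[\int_{\{t\leq a\leq t'\}}u^*(da\wedge\lambda)=\int_t^{t'}\ell.\]
So a uniform bound on $\ell$ and $E$ is a bound on Hofer energy. By Stokes' theorem and \eqref{eq:CS}, $|\ell(t')-\ell(t)|\leq\int_t^{t'}\ell+CE(u)$ for regular values $t<t'$. Gr\"onwall's inequality then gives, for any two regular values in $I$,
\begin{equation}\label{eq:Gron}
\ell(t')\leq e^{|t'-t|}\big(\ell(t)+CE(u)\big).
\end{equation}

\subsubsection{Curves of small energy}
The next lemma replaces the maximum principle.

\begin{lemma}\label{lem:cap}
There is $\hbar>0$ such that if $a$ attains a maximum $b$ and $u$ is proper over $(b-1,\infty)$, then $E(u)\geq\hbar$. The analogous statement holds for a minimum. In particular, a compact connected curve with $E(u)<\hbar$ has non-empty boundary, and on it
\[\textstyle\min_\pd a-1<a<\max_\pd a+1.\]
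\end{lemma}

\begin{proof}
The flux vanishes above $b$. By \eqref{eq:Gron}, the area of $\{a>b-1\}$ is at most a constant times $E(u)$. By Lemma~\ref{lem:mono} it is at least $cr_0^2$.
\end{proof}

Let $\eta$ be the constant of Lemma~\ref{lem:shadow} for the metric on $Y$ given by $J_0$.

\begin{lemma}\label{lem:ann}
There is $\delta\in(0,\hbar)$ with the following property. Let $u$ be a compact $J_0$-holomorphic annulus with $E(u)<\delta$, with $a=t-5$ on one boundary circle and $a=t+5$ on the other. Then at every point with $|a-t|\leq2$ we have $da\neq0$, and $|v|_\w\leq\eta|v|_0$ for all $v$ tangent to $u$.
\end{lemma}

\begin{proof}
Translate so that $t=0$. Identify the domain conformally with $A=[-5,5]_x\times(\R/\tau\Z)_y$, so that $a=x$ on $\pd A$. By Lemma~\ref{lem:cap}, $|a|\leq6$.

We first bound $\tau$ from below. Integration by parts and \eqref{eq:Lap} give
\[\int_A|\nabla a|^2-10\tau=\int_A|\nabla(a-x)|^2=-\int_A(a-x)\Delta a\leq\frac12\int_A|\nabla a|^2+CE(u).\]
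So the area of $u$ is at most $20\tau+C'E(u)$. It is at least $cr_0^2$, by Lemma~\ref{lem:mono} at a point where $a=0$. Thus $\tau\geq\tau_0>0$ once $\delta$ is small.

We claim that $a-x$ and $u_x-\pd_a$ tend to zero uniformly on $\{|x|\leq4\}$ as $E(u)\to0$. This implies the lemma. Indeed, Lemma~\ref{lem:cap} applied to the two outer annuli then shows that $|a|>2$ wherever $|x|\geq4$.

If the claim fails, take a sequence $u_k$ with $E(u_k)\to0$ that violates it by a fixed amount at points with $y=0$. Lift the $u_k$ to the strip $(-5,5)\times\R$. As $\tau_k\geq\tau_0$, the energy of the lifts tends to zero on compact sets. Their gradients are bounded on compact sets. Otherwise rescaling would produce a non-constant plane of zero energy on which $a$ is bounded and harmonic; then $a$ would be constant, and so would the plane. A subsequence therefore converges in $C^\infty_{\mathrm{loc}}$ to a map $u_\infty$ of zero energy, with first coordinate $a_\infty$.

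It remains to show that $a_\infty=x$, for then $\pd_xu_\infty=\pd_a$, a contradiction. For $0<\kappa\leq1$, the functions
\[w_k=\pm(a_k-x)+\kappa(a_k^2-25)\]
vanish on $\pd A_k$. By \eqref{eq:Lap} with $\kappa/13$ in place of $\kappa$,
\[\Delta w_k=(\pm1+2\kappa a_k)\Delta a_k+2\kappa|\nabla a_k|^2\geq-C_\kappa'\,\w(\pd_xu_k,\pd_yu_k).\]
Let $\varphi\geq0$ be a test function on the strip, and let $\varphi_k$ be the sum of its translates by $\tau_k\Z$. The $\varphi_k$ are bounded by a constant $K$ independent of $k$. Solve $-\Delta\psi_k=\varphi_k$ on $A_k$ with zero boundary values. The maximum principle gives $0\leq\psi_k\leq K(25-x^2)/2$. Therefore
\[\int\varphi\,w_k=\int_{A_k}\varphi_kw_k=-\int_{A_k}\psi_k\Delta w_k\leq13KC_\kappa'E(u_k)\longrightarrow0.\]
It follows that $\pm(a_\infty-x)\leq25\kappa$. Let $\kappa\to0$.
\end{proof}

\subsubsection{Stretching the neck}
A neighbourhood of $Y$ in $W$ is symplectomorphic to $(-\ep,\ep)_t\times Y$ with the form $\w+d(t\lambda_0)$, for small $\ep<1$. For $T\geq20$, embed the \emph{neck} $[-T,T]\times Y$ in this neighbourhood by
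\[t=\phi(a)=\ep\,\frac{\sinh a}{\cosh T}.\]
On the neck,
\[\Omega=\w+\phi'(a)\,(da\wedge\lambda+\sigma),\qquad\sigma=da\wedge(\lambda_0-\lambda)+\tanh(a)\,d\lambda_0.\]
The form $\sigma$ is bounded, independent of $T$, and vanishes on $F$. Also $0<\phi'\leq\ep$. By \eqref{eq:CS}, we may fix $\ep$ independently of $T$ so that
\begin{equation}\label{eq:tame}
\Omega(v,Jv)\geq\tfrac12|v|_\w^2+\tfrac12\phi'(a)|v|_0^2.
\end{equation}
Thus $J$ extends from the neck to an $\Omega$-tame structure $J_T$ on $W$. Where $|a|\geq T-3$ we have $\phi'\geq\ep e^{-3}$, and so
\begin{equation}\label{eq:edge}
\Omega(v,Jv)\geq c_1\big(|v|_0^2+|v|_\w^2\big),\qquad c_1=\ep e^{-3}/2.
\end{equation}

\begin{proposition}\label{prop:flux}
For every $L>0$ there is $\Lambda$, independent of $T$, with the following property. If $u:S^2\to W$ is a non-constant $J_T$-holomorphic sphere with $\int u^*\Omega\leq L$, then the part of $u$ in the neck has energy at most $2L$, and $\ell(t)\leq\Lambda$ for all regular values $|t|\leq T-3$.
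\end{proposition}

\begin{proof}
The energy bound follows from \eqref{eq:tame}. Below, $a$ is defined on the preimage of the neck, and ``bounded'' means bounded independently of $T$ and $u$.

\smallskip\noindent\emph{Step 1: marking the sphere.}
We construct a finite set $Z\subset S^2$ of bounded cardinality with this property:
\begin{quote}
$(*)$ If a disk $D\subset S^2\setminus Z$ is bounded by a component of a regular level $a^{-1}(t)$ with $|t|\leq T-3$, then $u(D)\subset[t-1,t+1]\times Y$.
\end{quote}

First consider the components of $S^2\setminus a^{-1}[-T+2,T-2]$ that contain a point with $|a|=T-1$. By Lemma~\ref{lem:mono} and \eqref{eq:edge}, each has $\Omega$-area at least $c_1cr_0^2$, so their number is bounded. Put one point of $Z$ in each.

Next, define an \emph{upper cap} to be a component of $\{a>b-1\}$, for some $b$, whose closure maps into the interior of the neck and on which $a$ has maximum $b$. If two upper caps meet, then one contains the other, which forces them to have the same $b$ and so to coincide. By Lemma~\ref{lem:cap}, there are at most $2L/\hbar$ upper caps. Define lower caps symmetrically, and put one point of $Z$ in every cap.

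Let $D$ be as in $(*)$. Each component of the first kind misses $\pd D$ and contains a point of $Z$, so it misses $D$. Thus $D$ has no point with $|a|=T-1$, and it maps into $(-T+1,T-1)\times Y$. If $b=\max_Da>t+1$, then the component of $\{a>b-1\}$ through a maximum point lies in $D$ and is an upper cap. This is impossible, as $D$ misses $Z$. The minimum is handled in the same way, which proves $(*)$.

\smallskip\noindent\emph{Step 2: most of the neck is good.}
For each integer $m$ with $8\leq|m|\leq T-10$, choose $t_m$ with $|t_m-m|<\frac12$ such that $t_m\pm5$ are regular values not attained on $Z$. Each component of $a^{-1}[t_m-5,t_m+5]$ is a compact subsurface of $S^2$ whose complement is a union of disks. Call $m$ \emph{good} if:
\begin{enumerate}
\item the energy of $u$ in $[m-7,m+7]\times Y$ is less than $\delta$; and
\item every component of $a^{-1}[t_m-5,t_m+5]$ has at most two complementary disks that meet $Z$.
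\end{enumerate}

Within one residue class modulo $15$, the intervals $[m-7,m+7]$ are disjoint. So at most $2L/\delta$ integers in the class violate (1). For each integer in the class violating (2), choose an offending component, and cut $S^2$ along the boundaries of these disjoint subsurfaces. The dual graph is a tree. The subtree spanned by the pieces meeting $Z$ has at most $|Z|$ leaves, and each chosen subsurface is a vertex of valence at least three in it. So at most $|Z|$ integers in the class violate (2). Hence the number of integers that are not good is bounded.

\smallskip\noindent\emph{Step 3: the good levels are almost orbits.}
Let $m$ be good, and let $S$ be a component of $a^{-1}[t_m-5,t_m+5]$ containing a point with $|a-t_m|\leq2$. Form $\widehat S$ by adding to $S$ all complementary disks that miss $Z$. By $(*)$, it maps into $[m-7,m+7]\times Y$, where $J=J_0$. It has energy less than $\delta$ and at most two boundary circles. By Lemma~\ref{lem:cap}, it must have boundary on both of the levels $t_m\pm5$. So $\widehat S$ is an annulus as in Lemma~\ref{lem:ann}.

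We conclude that every $t\in[m-1,m+1]$ is a regular value. Moreover each component of $a^{-1}(t)$, parametrized so that $\lambda(\dot\gamma)=1$, is a loop $\gamma$ in $Y$ with
\[|\dot\gamma-R|=|\dot\gamma|_\w\leq\eta.\]
The sum of the periods of these loops is $\ell(t)$.

\smallskip\noindent\emph{Step 4: the bound.}
Let $G$ be the union of the intervals $[m-1,m+1]$ over good $m$. Over each component of $G$, the map $a$ is a proper submersion. By Lemma~\ref{lem:shadow}, $\ell$ varies by a factor of at most four over that component, however long it is. By Step~2, $G$ has a bounded number of components, and $[-T+2,T-2]\setminus G$ has bounded length. Finally, \eqref{eq:edge} and the coarea formula provide a regular value $t\in[T-3,T-2]$ with $\ell(t)\leq L/c_1$. Start from this value and move down the neck, using the factor four on $G$ and \eqref{eq:Gron} elsewhere. After a bounded number of steps we obtain the required bound.
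\end{proof}

\subsubsection{Finite-energy curves}
A \emph{finite-energy curve} is a proper non-constant $J$-holomorphic map $v:S\to\R\times Y$ with $E(v)<\infty$ and bounded flux, where $S$ is connected, without boundary, and of finite topological type. Their asymptotics are as in the contact case \cite{HWZ}. We include the proof because $d\lambda$ need not annihilate $R$.

\begin{lemma}\label{lem:asym}
Each end of a finite-energy curve is conformally $[0,\infty)_x\times(\R/\Z)_y$. On it, $v$ converges exponentially, with all derivatives, to a cylinder $(\tau x+a_0,\gamma(\tau y))$, where $\tau\neq0$ and $\gamma$ is an orbit of $R$ with period $|\tau|$.
\end{lemma}

\begin{proof}
Suppose $\ell\leq\Lambda$. On an end, $a\to\pm\infty$. A function that increases linearly in $|a|$ from $0$ to $1$ over an interval of length $N$ has Dirichlet integral at most $\Lambda/N$ there. So the end has infinite modulus and is a half-cylinder.

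The gradient of $v$ is bounded on this half-cylinder. Otherwise, rescaling and translating in $a$ would give a non-constant plane with zero energy and bounded gradient. On it $a$ would be harmonic, hence affine and non-constant, so that $\int_{\{|a|\leq1\}}|\nabla a|^2=\infty$. But this integral is at most $2\Lambda$.

Consequently, translates of $v$ along any sequence $x_k\to\infty$ subconverge smoothly to a cylinder of zero energy and bounded gradient. Such a cylinder is $(\tau x+a_0,\gamma(\tau y))$ for an orbit $\gamma$, with $\tau=0$ allowed. The set of limiting loops in $Y$ is connected, and there are finitely many closed orbits of bounded period. So either all limits are constant, or they all have the same $\tau\neq0$ and cover the same orbit.

Suppose all limits are constant, so that $dv\to0$. As $|a|\to\infty$, we can find annuli $[x_0,x_1]\times\R/\Z$ arbitrarily far out on which $|a-t|\leq3$ for some $t$, with boundary circles near the levels $t\pm2$. Stokes' theorem for $(a-t)\lambda$ and \eqref{eq:CS} show that the area of such an annulus is at most a constant times the sum of its boundary length and its energy. This tends to zero, contradicting Lemma~\ref{lem:mono}. Hence $\tau\neq0$.

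Take coordinates $(\theta,z)\in\R/|\tau|\Z\times\R^{2n-2}$ on the appropriate cover of a tubular neighbourhood of $\gamma$, with $R=\pd_\theta$ along $z=0$. Flow lines satisfy $z'=B(\theta)z+O(|z|^2)$. For large $x$, the projection of $v(x,\cdot)$ to $Y$ is the graph of a function $z^x(\theta)$, which tends smoothly to zero.

Let $E(x)$ be the energy of $[x,\infty)\times\R/\Z$. By Stokes' theorem it equals, up to sign, the $\w$-area of the annulus $\{(\theta,rz^x(\theta)):0\leq r\leq1\}$. Since $\iota_{\pd_\theta}\w=O(|z|)$, we get $E(x)\leq C\|z^x\|_{H^1}^2$. Since $\gamma$ is non-degenerate, $\|z\|_{H^1}\leq C\|z'-Bz\|_{L^2}$ for periodic $z$. Absorbing the quadratic term, we obtain
\[E(x)\leq C\|z^x\|_{H^1}^2\leq C'\int_0^1|v_y(x,y)|_\w^2\,dy=-C'E'(x).\]
So $E(x)$ decays exponentially. By interpolation with the uniform derivative bounds, so do the $z$-component of $v$ and all its derivatives. Finally, $w=a+i\theta-\tau(x+iy)$ is single-valued, has bounded gradient, and satisfies $\bar\pd w=O(|z|+|dz|)$. Expanding in Fourier series shows that $w$ converges exponentially to a constant.
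\end{proof}

\begin{proposition}\label{prop:generic}
If $n\geq3$, there are $J\in\mathcal J_Y$ and $p\in(-1,1)\times Y$ such that no finite-energy curve passes through $p$.
\end{proposition}

\begin{proof}
A proper non-constant curve factors through a simple one by a proper branched covering; the proof of \cite[Prop.~2.5.1]{MS} uses only properness and the local structure of curves. The covering is surjective on $H_1(\,\cdot\,;\Q)$, so the simple curve underlying a finite-energy curve is again a finite-energy curve. It is thus enough to consider simple curves $v:S\to\R\times Y$.

\smallskip\noindent\emph{Tangencies with $F$.}
In a foliation chart for $F$, the transverse component $\zeta$ of $v$ satisfies $\zeta_x+J'\zeta_y=0$, where $J'$ is induced by $J$ on the quotient by $F$. Differentiating shows that $\zeta_x$ solves a linear Cauchy--Riemann equation. By the similarity principle, $v$ is tangent to $F$ either everywhere or at isolated points. In the first case $a$ is harmonic and non-constant, so $S$ has an end. By Lemma~\ref{lem:asym}, $v$ then lies in $\R\times\gamma$ for a closed orbit $\gamma$. There are countably many such cylinders, so we may disregard this case.

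\smallskip\noindent\emph{Fredholm theory.}
By Lemma~\ref{lem:asym}, finite-energy curves lie in the usual exponentially weighted Banach manifolds of maps \cite[Lecture~7]{Wen}. These come in countably many types. The theory is normally stated under the assumption $\iota_Rd\lambda=0$, which serves to make the linearized operator at an orbit cylinder block diagonal for the splitting $F\oplus\xi$.

In our case this operator is block triangular. Indeed, the leaves of $F$ are holomorphic, so it preserves $F$, where it acts as the standard $\bar\pd$. On the quotient it is given by the usual self-adjoint asymptotic operator of the linearized flow. The spectrum of a triangular asymptotic operator is the union of the spectra of its diagonal blocks. Hence the linearization at $v$ is Fredholm for small positive weights, and it stays Fredholm as the off-diagonal term is scaled to zero. The virtual dimension is therefore given by the standard formula
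\begin{equation}\label{eq:ind}
\operatorname{ind}(v)=(n-3)\chi(S)+2c_1^\Phi(v^*\xi)+\sum_{\gamma\in\Gamma_+}\mu^\Phi_{\mathrm{CZ}}(\gamma)-\sum_{\gamma\in\Gamma_-}\mu^\Phi_{\mathrm{CZ}}(\gamma).
\end{equation}
Here $\Gamma_\pm$ are the positive and negative asymptotic orbits, and $\Phi$ is a trivialization of $\xi$ over them.

\smallskip\noindent\emph{Transversality.}
A tangent vector to $\mathcal J_Y$ is an antilinear endomorphism that vanishes on $F$ and outside $(-1,1)\times Y$. At a point of $(-1,1)\times Y$, it can take any value on a given vector not in $F$. A simple curve that meets $(-1,1)\times Y$, and is not everywhere tangent to $F$, has an injective point there at which it is not tangent to $F$. The usual Sard--Smale argument \cite[Lecture~7]{Wen} therefore gives $J\in\mathcal J_Y$ for which all such curves are regular. They form countably many manifolds, of dimensions \eqref{eq:ind}.

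\smallskip\noindent\emph{The index.}
The flow preserves $\w$, so $E^s$ and $E^u$ are isotropic. They are complementary in $\xi\cong TY/\langle R\rangle$, so both are Lagrangian. Let $m^\Phi(\gamma)$ be the Maslov index of the loop $E^u|_\gamma$. We claim that $\mu_{\mathrm{CZ}}^\Phi(\gamma)=m^\Phi(\gamma)$; compare \cite{MP}.

The difference of the two sides does not depend on $\Phi$. It doubles when $\gamma$ is doubled, because $\gamma$ is hyperbolic. So we may assume $E^u|_\gamma$ is orientable, and use a symplectic trivialization in which $E^u$ and $E^s$ are constant. Then $m^\Phi(\gamma)=0$. The linearized flow commutes with the anti-symplectic involution $\mathrm{id}_{E^u}\oplus(-\mathrm{id}_{E^s})$, and conjugation by an anti-symplectic map reverses the sign of the Conley--Zehnder index. So $\mu_{\mathrm{CZ}}^\Phi(\gamma)=0$ as well, proving the claim.

The totally real subbundle $E^u$, orientable or not, determines a nowhere-vanishing section of $(\det_\C\xi)^{\otimes2}$. Along $\gamma$ this section has winding number $m^\Phi(\gamma)$. Hence
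\[2c_1^\Phi(v^*\xi)=-\sum_{\Gamma_+}m^\Phi(\gamma)+\sum_{\Gamma_-}m^\Phi(\gamma),\]
and \eqref{eq:ind} becomes
\[\operatorname{ind}(v)=(n-3)\chi(S)\leq2n-6.\]
The inequality is the only place where we use $n\geq3$. The spaces of curves with one marked point thus have dimension at most $2n-4$. Their images under evaluation have measure zero in the $2n$-manifold $(-1,1)\times Y$, and we choose $p$ outside these images and the orbit cylinders.
\end{proof}

\subsubsection{Completion of the proof}
Suppose that for some $L$, every tame almost-complex structure on $W$ has a non-constant sphere of area at most $L$ through every point. Take $J$ and $p$ from Proposition~\ref{prop:generic}. For a sequence $T_k\to\infty$, let $u_k$ be such a $J_{T_k}$-holomorphic sphere through the point $p$ of the neck.

By Proposition~\ref{prop:flux}, the part of $u_k$ in $[-N,N]\times Y$ has area at most $2N\Lambda+2L$ whenever $N\leq T_k-3$. Theorem~\ref{thm:FH} gives a proper non-constant curve $v:S\to\R\times Y$ through $p$, with $S$ connected and of genus zero. The forms $\w$ and $\psi(a)\,da\wedge\lambda$, for $\psi\geq0$, are non-negative on complex lines, so the bounds on their integrals pass to the limit. Thus $E(v)\leq2L$, and $v$ has flux at most $\Lambda$.

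For any $N>0$, every component of $\{|a|>N\}\subset S$ with non-compact closure has area at least $cr_0^2$ in $\{N<|a|<N+2\}$. The total area of that region is at most $4\Lambda+2L$. So the planar surface $S$ has finitely many ends, and hence finite topological type. Therefore $v$ is a finite-energy curve through $p$, contradicting Proposition~\ref{prop:generic}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Her}]
A closed symplectic manifold is uniruled if some genus-zero Gromov--Witten invariant with a point constraint, in a class $A\neq0$, is non-zero. Then every tame almost-complex structure has a non-constant sphere of area at most $\Omega(A)$ through every point, so Theorem~\ref{thm:Ano} excludes Anosov hypersurfaces. A closed hypersurface in $\R^{2n}$ lies in a ball, and that ball embeds in a rescaling of the uniruled manifold $\C P^n$ \cite{Gro}.
\end{proof}

\section{Further questions}\label{sec:further}

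Theorem~\ref{thm:crit} does not apply to a Liouville domain with vanishing intersection form. To see this, note that a closed anti-invariant form is self-dual and hence harmonic. Elliptic estimates then bound $\beta=d\nu$ on the end, and Stokes' theorem shows that the class $b$ of \S\ref{ssec:crit} satisfies $b^2=\int\beta\wedge\beta>0$. In particular, our method says nothing about the Anosov Liouville domains $I\times Y$. We therefore do not settle the following question from \cite[\S4.5]{Bei}.

\begin{question}
Must a connected four-dimensional Liouville domain with disconnected boundary have infinite alternative capacities?
\end{question}

For closed manifolds, Corollary~\ref{cor:Kahler} suggests a topological criterion for finiteness. Beyond the K\"ahler case, we can verify it only when Theorem~\ref{thm:crit} or Corollary~\ref{cor:Lag} applies.

\begin{question}
Does every closed symplectic 4-manifold with $b_2^+>1$ have infinite alternative capacities?
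\end{question}

\end{document}
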